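\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}

\title[The Shapiro--Shields theorem in the polydisc]{The Shapiro--Shields theorem for Hardy spaces in the polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the unit disc a sequence is interpolating for $H^p$ exactly when it is separated and generates a Carleson measure. We prove geometric characterizations of this kind in every dimension. A sequence is universally interpolating for $H^p(\D^d)$ for some $p\ne2$, or equivalently for all small $p$, if and only if it is weakly separated and satisfies the Chang--Stein open set condition. For each fixed $0<p<\infty$, $p\neq 2$, the Chang--Stein condition characterizes both the finite unions and the bounded hyperbolic perturbations of universally interpolating sequences. When $d\ge2$ the last two statements fail for $p=2$ and for $p=\infty$, and no amount of separation makes the condition sufficient for a prescribed $p$.
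\end{abstract}
\maketitle

\section{Introduction}

For $0<p<\infty$, the Hardy space $H^p=H^p(\D^d)$ consists of the holomorphic functions on the polydisc with
\[
\|f\|_p^p:=\sup_{0<r<1}\int_{\T^d}|f(r\zeta)|^p\,dm(\zeta)<\infty ,
\]
and $H^\infty$ consists of the bounded ones. Here $m$ is normalized Haar measure, and we write $|E|$ for $m(E)$. Every $f\in H^p$ satisfies
\[
w(z)|f(z)|^p\le\|f\|_p^p,\qquad\text{where } w(z):=\prod_{i=1}^d(1-|z^i|^2),\quad z=(z^1,\dots,z^d).
\]
Given a sequence $\Lambda=(\lambda_n)$ in $\D^d$, we therefore put $w_n=w(\lambda_n)$ and consider the restriction operator $T^p_\Lambda f=(w_n^{1/p}f(\lambda_n))_n$, with no weight if $p=\infty$. With the terminology of Chalmoukis and Dayan \cite{CD}, $\Lambda$ is
\begin{itemize}
\item \emph{simply interpolating} for $H^p$ if $T^p_\Lambda(H^p)\supseteq\ell^p$,
\item a \emph{Carleson sequence} for $H^p$ if $T^p_\Lambda(H^p)\subseteq\ell^p$,
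\item \emph{universally interpolating} for $H^p$ if it is both.
\end{itemize}

This paper is about recognizing universally interpolating sequences from the position of their points. Two geometric conditions are involved. The first uses the pseudo-hyperbolic distance
\[
\rho(z,z'):=\max_{1\le i\le d}\Big|\frac{z^i-z'^i}{1-\overline{z^i}z'^i}\Big| .
\]
We call $\Lambda$ \emph{weakly separated} if $\inf_{n\ne l}\rho(\lambda_n,\lambda_l)>0$. For the second, attach to $x\in\D$ the open arc $I_x\subseteq\T$ with center $x/|x|$ (center $1$ if $x=0$) and $|I_x|=1-|x|$. Attach to $z\in\D^d$ the rectangle $R_z=I_{z^1}\times\dots\times I_{z^d}$, and write $R_n=R_{\lambda_n}$. The \emph{Chang--Stein condition} asks for a constant $K$ such that
\begin{equation}\label{eq:chang}
\sum_{n:\,R_n\subseteq U}|R_n|\le K|U|\qquad\text{for every open set }U\subseteq\T^d .
\end{equation}
The least such constant will be denoted by $K(\Lambda)$.

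When $d=1$, \eqref{eq:chang} is Carleson's measure condition, and the two conditions together characterize interpolating sequences for every $p$. This is due to Carleson \cite{Carleson58} for $p=\infty$, to Shapiro and Shields \cite{SS61} for $1\le p<\infty$, and to Kabaila \cite{Kabaila} for $p<1$. Condition \eqref{eq:chang} alone characterizes finite unions of interpolating sequences, see \cite{DS}.

For $d\ge2$ much less has been known. Varopoulos \cite{Var72} proved that both conditions are necessary for $H^\infty$. Berndtsson, Chang and Lin \cite{BCL} showed that they are not sufficient, and that the stronger condition $\inf_n\prod_{l\ne n}\rho(\lambda_n,\lambda_l)>0$ is sufficient but not necessary. Amar found that interpolation depends on $p$ \cite{Amar80}, and he gave sufficient conditions which presuppose the existence of suitable dual functions \cite{Amar08,Amar20}. It follows from \cite{Amar20} that simple and universal interpolation agree for $p\ge4$, while they differ for $1\le p\le2$ \cite{CD}. Very recently Limani, Perfekt and Rydhe \cite{LPR} answered a question from \cite{CD} by constructing measures which are Carleson for $H^2(\D^2)$, and even for $H^1(\D^2)$, but violate the open set condition.

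These results suggest that \eqref{eq:chang} is neither necessary nor sufficient for interpolation by holomorphic functions when $p$ is finite. Our first theorem shows that, together with separation, it is in fact exactly the right condition for the Hardy scale as a whole. To state it, put
\[
k(z,z'):=\prod_{i=1}^d\frac{(1-|z^i|^2)(1-|z'^i|^2)}{|1-\overline{z^i}z'^i|^2},\qquad
\Delta(\Lambda):=\sup_n\sum_{l\ne n}k(\lambda_n,\lambda_l).
\]
This is the column boundedness constant of \cite{CD}. It satisfies $\Delta(\Lambda)\le C_dK(\Lambda)$.

\begin{thm}\label{thm:main}
For a sequence $\Lambda$ in $\D^d$ the following are equivalent.
\begin{itemize}
\item[(a)] $\Lambda$ is weakly separated and satisfies the Chang--Stein condition.
\item[(b)] $\Lambda$ is universally interpolating for $H^p(\D^d)$ for some $0<p<\infty$, $p\ne2$.
\item[(c)] $\Lambda$ is universally interpolating for $H^p(\D^d)$ for all sufficiently small $p>0$.
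\end{itemize}
In {\rm(c)} one can take every $p\le 1/(1+\Delta(\Lambda))$.
\end{thm}

The second theorem concerns a fixed exponent, which may be arbitrarily large. Two sequences $(\lambda_n)$ and $(\lambda'_n)$ are \emph{at bounded distance} if $\sup_n\rho(\lambda_n,\lambda_n')<1$.

\begin{thm}\label{thm:fixed}
Let $0<p<\infty$, $p\ne2$. For a sequence $\Lambda$ in $\D^d$ the following are equivalent.
\begin{itemize}
\item[(a)] $\Lambda$ satisfies the Chang--Stein condition.
\item[(b)] $\Lambda$ is a finite union of universally interpolating sequences for $H^p(\D^d)$.
\item[(c)] $\Lambda$ is at bounded distance from a universally interpolating sequence for $H^p(\D^d)$.
\end{itemize}
For $p=2$ it is still true that {\rm(a)} implies {\rm(b)} and {\rm(c)}.
\end{thm}

So the dependence on $p$ disappears, except at $p=2$, once we allow finite unions or bounded displacements. The closest earlier work is that of Thomas \cite{Thomas} on $H^1$ of the unit ball, where the Carleson condition is tested on single balls and no exponent is exceptional.

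The dependence on $p$ for an individual sequence is also restricted. Let $\cE(\Lambda)$ be the set of $p\in(0,\infty)$ for which $\Lambda$ is universally interpolating for $H^p$.

\begin{coro}\label{coro:exponents}
If $\Lambda$ is weakly separated and satisfies \eqref{eq:chang}, then $\cE(\Lambda)$ is an interval with endpoints $0$ and $p_\Lambda\in(0,\infty]$, and for every partition $\Lambda=\Lambda_1\cup\Lambda_2$
\[
\frac1{p_\Lambda}\le\frac1{p_{\Lambda_1}}+\frac1{p_{\Lambda_2}} .
\]
For any other sequence $\cE(\Lambda)$ is either empty or equal to $\{2\}$. The latter case occurs for every $d\ge2$.
\end{coro}

The inequality is a counterpart for finite exponents of Varopoulos' theorem on the union of two interpolation sets \cite{Var71}. The example with $\cE(\Lambda)=\{2\}$ comes from \cite{LPR} and the solution of the Kadison--Singer problem \cite{MSS}. It shows that $p=2$ has to be excluded from both theorems, and it is the only place where these two papers are used.

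Our last theorem accounts for the remaining restrictions. A sequence is a \emph{uniqueness set} for $H^p$ if only the zero function of $H^p$ vanishes on it.

\begin{thm}\label{thm:sharp}
Let $d\ge2$. For every integer $L\ge1$ there is a weakly separated sequence $\Lambda\subseteq\D^d$ with
\[
K(\Lambda)\le4L,\qquad \lim_{n\to\infty}\ \inf_{l\ne n}\rho(\lambda_n,\lambda_l)=1,
\]
and the following property. If $0\le\eta<1$ and $\rho(\lambda_n,\lambda'_n)\le\eta$ for all $n$, then $(\lambda_n')$ is a uniqueness set for $H^p(\D^d)$ for every $p>C/L$. The constant $C$ depends only on $d$ and $\eta$.
\end{thm}

An interpolating sequence is never a uniqueness set, so here $p_\Lambda$ is comparable to $1/L$. The range of exponents in Theorem \ref{thm:main} is thus of the correct order. Moreover, for a prescribed $p$, neither wide separation nor a displacement of prescribed size turns \eqref{eq:chang} into a sufficient condition. This contrasts with Bergman spaces, where wide separation suffices \cite{Rochberg}. Finally, the sequence satisfies neither (b) nor (c) of Theorem \ref{thm:fixed} with $p=\infty$.

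We do not obtain a geometric test for deciding whether a given sequence is interpolating for a given exponent. Proposition \ref{prop:reflection} shows that no such test can be phrased in terms of the moduli of the coordinates and their mutual distances. Nor do we characterize simple interpolation for $p\le2$.

The proofs are elementary. Section \ref{sec:kernels} establishes the necessity of \eqref{eq:chang}. Section \ref{sec:unions} provides a substitute for Blaschke products, namely a product with one factor for each piece of a partition of $\Lambda$. Section \ref{sec:columns} shows that a sequence satisfying \eqref{eq:chang} is interpolating when $\Delta(\Lambda)$ is small, and that this can be arranged by splitting it or by moving it. Theorems \ref{thm:main} and \ref{thm:fixed} and the corollary are deduced in Section \ref{sec:proof}. Theorem \ref{thm:sharp} is proved in Section \ref{sec:sharp}.

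\section{Szeg\H{o} kernels and the Chang--Stein condition}\label{sec:kernels}

We identify functions in $H^p$ with their boundary values and refer to \cite{Rudin} for their basic properties. Let $P_z$ be the product Poisson kernel, $P[h](z)=\int P_zh\,dm$, and let $M$ be the strong maximal operator on $\T^d$, which is bounded on $L^q$ for $q>1$. The conjugate exponent of $q$ is $q'$. We normalize the Szeg\H{o} kernel as
\[
\psi_z(\zeta):=\prod_{i=1}^d\frac{1-|z^i|^2}{1-\overline{z^i}\zeta^i},\qquad \psi_n:=\psi_{\lambda_n}.
\]
It has no zeros, so its real powers are defined, with $\psi_z^t(z)=1$. Directly from the definitions, $\langle f,\psi_z\rangle=w(z)f(z)$ for $f\in H^1$, and
\begin{equation}\label{eq:identities}
|\psi_z|^2=w(z)P_z\ \text{ on }\T^d,\qquad w(z')|\psi_z(z')|^2=w(z)k(z,z').
\end{equation}
We also need the standard estimates
\begin{equation}\label{eq:size}
|\psi_z|\le C_d\,M\one_{R_z}\ \text{ on }\T^d,\qquad \int_{\T^d}|\psi_z|^s\,dm\le C_{d,s}\,w(z)\quad(s>1),
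\end{equation}
and $|R_z|\le w(z)\le2^d|R_z|$.

\begin{thm}[Chang \cite{Chang}]\label{thm:chang}
Let $1<q<\infty$. The inequality
\[
\sum_nw_n|P[h](\lambda_n)|^q\le C\|h\|_q^q,\qquad h\in L^q(\T^d),
\]
holds if and only if $\Lambda$ satisfies \eqref{eq:chang}. The best $C$ is comparable to $K(\Lambda)$, with factors depending only on $d$ and $q$.
\end{thm}

Indeed, in any dimension, $P[\one_U](z)\ge c_d$ when $R_z\subseteq U$, and $|P[h](z)|>t$ implies $R_z\subseteq\{Mh>c_dt\}$.

Since $|f|^{p/2}\le P[|f|^{p/2}]$ for $f\in H^p$, the case $q=2$ gives
\begin{equation}\label{eq:embedding}
\sum_nw_n|f(\lambda_n)|^p\le C_dK(\Lambda)\|f\|_p^p,\qquad 0<p<\infty .
\end{equation}
Taking $p=2$ and $f=\psi_z$ we get
\begin{equation}\label{eq:berezin}
\Delta(\Lambda)\le\sup_{z\in\D^d}\sum_nk(z,\lambda_n)\le C_dK(\Lambda).
\end{equation}
Condition \eqref{eq:chang} clearly passes to finite unions. By Theorem \ref{thm:chang} and Harnack's inequality it also passes to sequences at bounded distance.

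From now on we use the space $\ell^p(w)$ of sequences with $\sum w_n|a_n|^p<\infty$. If $\Lambda$ is simply interpolating for $H^p$, then $f(\lambda_n)=a_n$ can be solved with $\|f\|_p\le C\|a\|_{\ell^p(w)}$. This follows from the open mapping theorem for $F$-spaces, applied to the graph of the restriction operator (compare \cite[Lemma 2.1]{CD}). Likewise, for a Carleson sequence the restriction operator is bounded, and we call its norm the Carleson constant.

The necessity of \eqref{eq:chang} rests on the next lemma. H\"older's inequality on a set of small measure plays a similar role in \cite{LPR}.

\begin{lem}\label{lem:random}
Let $0<s<2$ and $t>1/s$. Let $U\subseteq\T^d$ be open, let $F$ be a finite set of indices with $R_n\subseteq U$ for $n\in F$, and put $W=\sum_{n\in F}w_n$. If $\varepsilon_n$ are independent random signs, then
\[
\E\Big\|\sum_{n\in F}\varepsilon_n\psi_n^t\Big\|_s^s\le C_{d,s,t}\,W^{s/2}|U|^{1-s/2}.
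\]
\end{lem}

\begin{proof}
Choose $a$ with $2/s-1<a<2t-1$ and let $v=M\one_U$. By \eqref{eq:size}, on $\T^d$ we have
\[
\E\Big|\sum_{n\in F}\varepsilon_n\psi_n^t\Big|^s\le\Big(\sum_{n\in F}|\psi_n|^{2t}\Big)^{s/2}\le Cv^{as/2}\Big(\sum_{n\in F}|\psi_n|^{2t-a}\Big)^{s/2}.
\]
By H\"older's inequality the integral of the right hand side is at most
\[
C\Big(\int v^{as/(2-s)}dm\Big)^{1-s/2}\Big(\sum_{n\in F}\int|\psi_n|^{2t-a}dm\Big)^{s/2}.
\]
Both $as/(2-s)$ and $2t-a$ exceed $1$. Hence the first integral is at most $C|U|$ by the maximal theorem, and the sum is at most $CW$ by \eqref{eq:size}.
\end{proof}

\begin{prop}\label{prop:necessity}
Suppose that $\Lambda$ is a Carleson sequence for $H^p$ with $0<p<2$, or that it is simply interpolating for $H^p$ with $2<p<\infty$. Then $K(\Lambda)$ is bounded in terms of $d$, $p$ and the Carleson or interpolation constant.
\end{prop}

\begin{proof}
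With $U,F,W$ as in the lemma, we have to prove that $W\le C|U|$.

Let $p<2$ and $f_\varepsilon=\sum_{n\in F}\varepsilon_n\psi_n^{2/p}$. Flipping $\varepsilon_n$ changes $f_\varepsilon(\lambda_n)$ by $2$, so $|f_\varepsilon(\lambda_n)|\ge1$ with probability at least $1/2$. Hence
\[
\frac W2\le\E\sum_{n\in F}w_n|f_\varepsilon(\lambda_n)|^p\le C\,\E\|f_\varepsilon\|_p^p\le CW^{p/2}|U|^{1-p/2}.
\]

Let $p>2$ and $s=p'$. For each choice of signs take $f_\varepsilon\in H^p$ with $f_\varepsilon(\lambda_n)=\varepsilon_n$ for $n\in F$ and $\|f_\varepsilon\|_p\le CW^{1/p}$. Then
\[
W=\Big\langle f_\varepsilon,\sum_{n\in F}\varepsilon_n\psi_n\Big\rangle\le CW^{1/p}\Big\|\sum_{n\in F}\varepsilon_n\psi_n\Big\|_s .
\]
Divide by $W^{1/p}$, raise to the power $s$ and take expectations. The lemma with $t=1$ gives $W\le CW^{s/2}|U|^{1-s/2}$.
\end{proof}

\begin{rem}
By \eqref{eq:embedding}, for $p>2$ the word ``universally'' can therefore be replaced by ``simply'' in all of our statements.
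\end{rem}

\section{Unions of interpolating sequences}\label{sec:unions}

Following Amar, we call $\Lambda$ \emph{dual bounded} in $H^q$, $0<q<\infty$, if there are functions $f_n$ with
\[
f_n(\lambda_l)=\delta_{nl},\qquad\|f_n\|_q\le Cw_n^{1/q}.
\]
Simply interpolating sequences are dual bounded, and dual bounded sequences are weakly separated. To see the latter, recall that for an automorphism $\varphi=(\varphi_1,\dots,\varphi_d)$ acting coordinatewise the map
\begin{equation}\label{eq:mobius}
f\mapsto(f\circ\varphi)\prod_i(\varphi_i')^{1/q}
\end{equation}
is an isometry of $H^q$. If $\varphi(0)=\lambda_n$, it sends $w_n^{-1/q}f_n$ to a function of norm at most $C$ and of modulus $1$ at the origin. Such functions have no zeros in a fixed neighborhood of the origin.

A weakly separated union of interpolating sequences for $H^p$ need not be interpolating for the same space. The next proposition says that only the exponent can deteriorate, and by an amount that does not depend on the separation constant.

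\begin{prop}\label{prop:union}
Let $\Lambda$ be weakly separated with $\Delta(\Lambda)<\infty$. Suppose that $\Lambda=\Lambda_1\cup\dots\cup\Lambda_N$, where $\Lambda_j$ is simply interpolating for $H^{p_j}$, $0<p_j<\infty$. Then $\Lambda$ is dual bounded in $H^q$, where $1/q=1/p_1+\dots+1/p_N$.
\end{prop}

\begin{proof}
Let $\gamma=\inf_{n\ne l}\rho(\lambda_n,\lambda_l)$. Fix $n$ and set
\[
b_i(z)=\frac{z^i-\lambda_n^i}{1-\overline{\lambda_n^i}z^i},\qquad i=1,\dots,d .
\]
For each $l\ne n$ choose $i(l)$ with $|b_{i(l)}(\lambda_l)|\ge\gamma$.

Now fix $j$, and write $p=p_j$ and $h=\psi_n^{2/p}$. By \eqref{eq:identities},
\[
\|h\|_p^p=w_n,\qquad\sum_{l\ne n}w_l|h(\lambda_l)|^p\le\Delta(\Lambda)w_n .
\]
For each $i$ consider the data on $\Lambda_j$ which equal $h(\lambda_l)/b_i(\lambda_l)$ at the points with $l\ne n$ and $i(l)=i$, and vanish at all other points of $\Lambda_j$. Their norm in $\ell^p(w)$ is at most $\gamma^{-1}(\Delta(\Lambda)w_n)^{1/p}$. They are therefore interpolated by some $g_i\in H^p$ with $\|g_i\|_p\le Cw_n^{1/p}$, where $C$ does not depend on $n$. Put
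\[
f_{n,j}=h-\sum_{i=1}^db_ig_i .
\]
Every $b_i$ vanishes at $\lambda_n$, so $f_{n,j}(\lambda_n)=1$, whether or not $\lambda_n$ belongs to $\Lambda_j$. By construction $f_{n,j}$ vanishes on $\Lambda_j\setminus\{\lambda_n\}$, and $\|f_{n,j}\|_{p_j}\le Cw_n^{1/p_j}$.

The product $f_n=f_{n,1}\cdots f_{n,N}$ satisfies $f_n(\lambda_l)=\delta_{nl}$, and $\|f_n\|_q\le Cw_n^{1/q}$ by H\"older's inequality.
\end{proof}

The way back from dual boundedness to interpolation is Amar's \cite{Amar08,Amar20}. His statements carry restrictions on $q$ or on $d$, so we include a proof.

\begin{lem}\label{lem:amar}
Let $\Lambda$ be dual bounded in $H^q$, $0<q<\infty$.
\begin{itemize}
\item[(a)] $\Lambda$ is simply interpolating for $H^p$ whenever $p\le\min(1,q)$.
\item[(b)] If $\Lambda$ satisfies \eqref{eq:chang}, it is universally interpolating for $H^p$ whenever $p<q$.
\end{itemize}
\end{lem}

\begin{proof}
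(a) By H\"older's inequality and \eqref{eq:identities}, the functions $g_n=f_n\psi_n^{2/p-2/q}$ satisfy $\|g_n\|_p^p\le Cw_n$. As $p\le1$, the series $\sum a_ng_n$ converges in $H^p$ for $a\in\ell^p(w)$, and it interpolates $a$.

(b) In view of (a) and \eqref{eq:embedding}, it remains to solve the interpolation problem when $1<p<q$. For finitely supported $a$ let $f=\sum a_nf_n\psi_n^{2/q'}$, so that $f(\lambda_n)=a_n$. If $h\in L^{p'}(\T^d)$, then
\[
\int|f_n||\psi_n|^{2/q'}|h|\,dm\le\|f_n\|_q\big(w_nP[|h|^{q'}](\lambda_n)\big)^{1/q'}\le Cw_nP[|h|^{q'}](\lambda_n)^{1/q'} .
\]
Sum over $n$ and apply Theorem \ref{thm:chang} with the exponent $p'/q'>1$. This gives
\[
\int|fh|\,dm\le C\|a\|_{\ell^p(w)}\Big(\sum_nw_nP[|h|^{q'}](\lambda_n)^{p'/q'}\Big)^{1/p'}\le C\|a\|_{\ell^p(w)}\|h\|_{p'} .
\]
Thus $a\mapsto f$ extends to a bounded right inverse of the restriction operator.
\end{proof}

\section{Gram matrices with small columns}\label{sec:columns}

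The numbers $k(\lambda_n,\lambda_l)$ are the squared moduli of the entries of the Gram matrix of the normalized Szeg\H{o} kernels. When their off-diagonal sums are small, the squares of the kernels give an approximate solution of the interpolation problem. The use of this device in $H^1$, together with a splitting of the sequence, goes back to Thomas \cite{Thomas}; see also \cite[Section 4]{CD}. We add the observation that \eqref{eq:chang} carries the smallness from $p=1$ to all finite $p$.

\begin{prop}\label{prop:small}
\begin{itemize}
\item[(a)] If $\Delta(\Lambda)<1$, then $\Lambda$ is simply interpolating for $H^1$.
\item[(b)] Given $0<p<\infty$ and $K>0$ there is $\varepsilon=\varepsilon(d,p,K)>0$ such that every sequence with $K(\Lambda)\le K$ and $\Delta(\Lambda)\le\varepsilon$ is universally interpolating for $H^p$.
\end{itemize}
\end{prop}

\begin{proof}
Let $Ea=\sum_na_n\psi_n^2$. The restriction of $Ea$ to $\Lambda$ is $(I+A)a$, where $A_{ln}=\psi_n(\lambda_l)^2$ for $l\ne n$ and $A_{nn}=0$. By \eqref{eq:identities}, $E$ is a contraction from $\ell^1(w)$ to $H^1$, and
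\[
\|A\|_{\ell^1(w)\to\ell^1(w)}=\sup_n\frac1{w_n}\sum_{l\ne n}w_l|\psi_n(\lambda_l)|^2=\Delta(\Lambda).
\]
If $\Delta(\Lambda)<1$, then $E(I+A)^{-1}a$ interpolates $a$. This proves (a). With Lemma \ref{lem:amar}(a) and \eqref{eq:embedding} it also proves (b) for $p\le1$.

Let $1<q<\infty$ and $G=\sum_n|a_n||\psi_n|^2$ on $\T^d$. For $h\ge0$, Theorem \ref{thm:chang} yields
\[
\int Gh\,dm=\sum_n|a_n|w_nP[h](\lambda_n)\le CK^{1/q'}\|a\|_{\ell^q(w)}\|h\|_{q'} .
\]
Moreover $\sum_n|a_n||\psi_n(\lambda_l)|^2\le P[G](\lambda_l)$. A second application of Theorem \ref{thm:chang} now gives
\begin{equation}\label{eq:absolute}
\|G\|_q\le CK^{1/q'}\|a\|_{\ell^q(w)},\qquad
\big\|\big(|\psi_n(\lambda_l)|^2\big)_{l,n}\big\|_{\ell^q(w)\to\ell^q(w)}\le CK,
\end{equation}
with $C=C(d,q)$. In particular $E$ maps $\ell^q(w)$ into $H^q$, and $A$ has norm at most $CK$ on $\ell^q(w)$. For $1<p<\infty$, the Riesz--Thorin theorem between $1$ and $q=2p$ gives
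\[
\|A\|_{\ell^p(w)\to\ell^p(w)}\le\Delta(\Lambda)^{\frac1{2p-1}}(CK)^{\frac{2p-2}{2p-1}} .
\]
This is less than $1$ if $\varepsilon$ is small, and we conclude as before.
\end{proof}

We will make $\Delta$ small in two ways. Both depend on the following form of the minimization argument used by Lov\'asz \cite{Lovasz} to decompose graphs.

\begin{lem}\label{lem:selection}
Let $X_1,X_2,\dots$ be nonempty finite sets. For $n\ne l$ let $e_{nl}\ge0$ be a function on $X_n\times X_l$ with $e_{nl}(x,x')=e_{ln}(x',x)$. Assume that
\[
\frac1{\#X_n}\sum_{x\in X_n}\sum_{l\ne n}e_{nl}(x,x_l)\le\varepsilon
\]
for every $n$ and every choice of $x_l\in X_l$, $l\ne n$. Then there are $x_n\in X_n$ such that $\sum_{l\ne n}e_{nl}(x_n,x_l)\le\varepsilon$ for all $n$.
\end{lem}

\begin{proof}
Given $J$, choose $x_1,\dots,x_J$ so as to minimize $\sum_{n<l\le J}e_{nl}(x_n,x_l)$. For $n\le J$ the element $x_n$ then minimizes $x\mapsto\sum_{l\le J,\,l\ne n}e_{nl}(x,x_l)$, and this minimum is at most the average, hence at most $\varepsilon$. Along a subsequence of $J\to\infty$ each $x_n$ is eventually constant. The limiting choice satisfies the required bound for every finite partial sum.
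\end{proof}

\begin{coro}\label{coro:split}
If $\Delta(\Lambda)<\infty$ and $N\ge1$, there is a partition $\Lambda=\Lambda_1\cup\dots\cup\Lambda_N$ with $\Delta(\Lambda_j)\le\Delta(\Lambda)/N$ for all $j$.
\end{coro}

\begin{proof}
Take $X_n=\{1,\dots,N\}$ and $e_{nl}(x,x')=k(\lambda_n,\lambda_l)\delta_{xx'}$.
\end{proof}

To move a sequence we use the following familiar estimate in one variable. If $x,x'\in\D$, $y=|I_x|$, $y'=|I_{x'}|$, and $\delta$ is the normalized arc distance between the centers of $I_x$ and $I_{x'}$, then
\begin{equation}\label{eq:k}
1-\rho(x,x')^2=k(x,x')\asymp\frac{yy'}{(y+y'+\delta)^2}
\end{equation}
with absolute constants.

\begin{prop}\label{prop:move}
If $\Lambda$ satisfies \eqref{eq:chang} and $N\ge2$, there is a sequence $\Lambda'$ at bounded distance from $\Lambda$ with
\[
K(\Lambda')\le C_dK(\Lambda),\qquad\Delta(\Lambda')\le C_dK(\Lambda)N^{-1/2}.
\]
\end{prop}

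\begin{proof}
Cut each side of $R_n$ into $N$ equal arcs, and let $X_n$ be the set of the $N^d$ points $z$ for which $R_z$ is one of the resulting rectangles. We will choose $\lambda'_n\in X_n$. By \eqref{eq:k}, any such choice has $1-\rho(\lambda_n,\lambda_n')^2\ge c/N$.

Any such choice also satisfies the first inequality. Given an open set $U_0$, let $U_i=\{M_i\one_{U_{i-1}}>1/(2N)\}$ for $i=1,\dots,d$, where $M_i$ is the uncentered maximal operator in the $i$-th variable. These sets are open, and $|U_i|\le CN|U_{i-1}|$ by the weak type inequality. If $R_{\lambda_n'}\subseteq U_0$, then enlarging one side at a time shows that $R_n\subseteq U_d$. Hence
\[
\sum_{R_{\lambda_n'}\subseteq U_0}|R_{\lambda_n'}|\le N^{-d}K(\Lambda)|U_d|\le C^dK(\Lambda)|U_0| .
\]

For the second inequality we begin with one variable and the notation of \eqref{eq:k}. Let $x_1,\dots,x_N$ correspond to the pieces of $I_x$, and let $x^*$ correspond to any one piece of $I_{x'}$. We claim that
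\begin{equation}\label{eq:average}
\frac1N\sum_{j=1}^Nk(x_j,x^*)\le Ck(x,x')\min\Big(1,\frac{y+y'}{Ny}\Big).
\end{equation}
If $\delta_j$ is the distance between the centers of $I_{x_j}$ and $I_{x^*}$, then
\[
k(x_j,x^*)\asymp\frac{yy'}{(y+y'+N\delta_j)^2}.
\]
When $\delta\ge y+y'$ we have $\delta_j\ge\delta/2$, so each term is at most $CN^{-2}k(x,x')$ and \eqref{eq:average} holds. When $\delta<y+y'$ we have $k(x,x')\asymp yy'/(y+y')^2$, so each term is at most $Ck(x,x')$. In addition, the centers of the arcs $I_{x_j}$ are at least $y/N$ apart, so for each integer $\nu\ge0$ at most two indices satisfy $\nu y\le N\delta_j<(\nu+1)y$. Therefore
\[
\sum_jk(x_j,x^*)\le C\sum_{\nu\ge0}\frac{yy'}{(y+y'+\nu y)^2}\le\frac{Cy'}{y+y'}\le Ck(x,x')\frac{y+y'}y,
\]
which completes the proof of \eqref{eq:average}.

Return to $\D^d$ and fix $n$. Let $F$ be the set of indices $l$ such that every side of $R_l$ is more than $\sqrt N$ times as long as the corresponding side of $R_n$. Both $k$ and $X_n$ are products over the coordinates. For $l\notin F$ the minimum in \eqref{eq:average} is at most $2/\sqrt N$ in some coordinate. So for any points $z_l\in X_l$,
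\[
\frac1{\#X_n}\sum_{z\in X_n}\sum_{l\ne n}k(z,z_l)\le\frac C{\sqrt N}\Delta(\Lambda)+C\sum_{l\in F}k(\lambda_n,\lambda_l).
\]
If $F$ is not empty, there is a point $\tilde\lambda\in\D^d$ whose rectangle is concentric with $R_n$ and has sides $\sqrt N$ times as long. By \eqref{eq:k}, $k(\lambda_n,\lambda_l)\le CN^{-d/2}k(\tilde\lambda,\lambda_l)$ for $l\in F$. Hence by \eqref{eq:berezin} the right hand side above is at most $C_dK(\Lambda)N^{-1/2}$. Lemma \ref{lem:selection} with $e_{nl}=k$ provides the points $\lambda_n'$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:fixed}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (c) implies (b). If (b) holds, then $\Lambda$ is dual bounded, hence weakly separated, and Proposition \ref{prop:necessity} gives \eqref{eq:chang}.

Assume (a). Then $\Delta=\Delta(\Lambda)$ is finite by \eqref{eq:berezin}. Let $N$ be the integer with $\Delta<N\le\Delta+1$. By Corollary \ref{coro:split} and Proposition \ref{prop:small}(a), $\Lambda$ is a union of $N$ simply interpolating sequences for $H^1$. By Proposition \ref{prop:union} it is dual bounded in $H^{1/N}$. By Lemma \ref{lem:amar}(a) it is simply interpolating for $H^p$ for all $p\le1/N$, and in particular for all $p\le1/(1+\Delta)$. It is a Carleson sequence by \eqref{eq:embedding}.
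\end{proof}

\begin{rem}
Except for its last sentence, the argument uses only weak separation and $\Delta<\infty$, that is,
\[
\inf_n\prod_{l\ne n}\big(1-k(\lambda_n,\lambda_l)\big)>0 .
\]
For $d=1$ this is Carleson's original product condition. In every dimension it thus implies simple interpolation for $p\le1/(1+\Delta)$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
For $p\ne2$, universally interpolating sequences satisfy \eqref{eq:chang} by Proposition \ref{prop:necessity}. The condition passes to finite unions and to sequences at bounded distance, so each of (b) and (c) implies (a).

Assume (a) and let $0<p<\infty$. The pieces given by Corollary \ref{coro:split} and the sequence given by Proposition \ref{prop:move} have Chang--Stein constants bounded independently of $N$, while their constants $\Delta$ tend to $0$ as $N\to\infty$. For large $N$, Proposition \ref{prop:small}(b) gives (b) and (c).
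\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:exponents}]
Let $\Lambda$ be weakly separated and satisfy \eqref{eq:chang}. Then $\cE(\Lambda)$ is nonempty by Theorem \ref{thm:main}, and by Lemma \ref{lem:amar}(b) it contains $(0,q)$ whenever it contains $q$. If $p_j<p_{\Lambda_j}$ for $j=1,2$, then Proposition \ref{prop:union} and Lemma \ref{lem:amar}(b) give $1/p_\Lambda\le1/p_1+1/p_2$, and we let $p_j\to p_{\Lambda_j}$. For all other sequences, $\cE(\Lambda)\subseteq\{2\}$ by Theorem \ref{thm:main}.

It remains to find a sequence that is universally interpolating for $H^2$ and violates \eqref{eq:chang}. By \cite[Theorem 1.2]{LPR} there are finite sets $Y_j\subseteq\D^2$ with uniformly bounded Carleson constants for $H^2$ and with $K(Y_j)\to\infty$. We regard them as subsets of $\D^d$ by appending zeros. By Proposition \ref{prop:necessity} their Carleson constants for $H^1$ tend to infinity. Carleson constants are invariant under the automorphisms in \eqref{eq:mobius}. So we may push the sets toward the boundary one after the other, until
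\[
\sum_{z\in Y_j}\ \sum_{z'\in Y_1\cup\dots\cup Y_{j-1}}k(z,z')\le2^{-j}.
\]
The Gram matrix of the normalized Szeg\H{o} kernels of $Y=\bigcup_jY_j$ is then a bounded block diagonal matrix plus a Hilbert--Schmidt matrix. Thus $Y$ is a Carleson sequence for $H^2$, but not for $H^1$.

A sequence of unit vectors with bounded Gram matrix is a finite union of Riesz sequences; this is the Feichtinger conjecture, which follows from \cite{MSS} and \cite{CCLV}. Hence $Y$ is a finite union of universally interpolating sequences for $H^2$. One of them is not a Carleson sequence for $H^1$, and by \eqref{eq:embedding} it violates \eqref{eq:chang}.
\end{proof}

\begin{rem}[The unit ball]
In the unit ball of $\mathbb{C}^d$, take $w(z)=(1-|z|^2)^d$ and $\psi_z=w(z)(1-\langle\cdot,z\rangle)^{-d}$, define $P_z$ and $k$ by \eqref{eq:identities}, and let $R_z$ and $M$ be the nonisotropic balls and maximal operator. Then \eqref{eq:size} and Theorem \ref{thm:chang} hold, and in Proposition \ref{prop:union} the $b_i$ can be taken to be the coordinates of an automorphism sending $\lambda_n$ to $0$. So the same proofs give Theorem \ref{thm:main} and the equivalence of {\rm(a)} and {\rm(b)} in Theorem \ref{thm:fixed} for the ball. There \eqref{eq:chang} is the usual Carleson condition, and $p=2$ is not exceptional \cite{Hormander}.
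\end{rem}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

The plan is to average Jensen's formula against a product of Riesz type which is invariant under $\zeta\mapsto e^{i\theta}\zeta$. Each new factor halves the support, and this keeps the Chang--Stein constant bounded. Between two factors the zeros raise the average of $\log|f|$ by a multiple of $L$, whereas membership in $H^p$ allows only a multiple of $1/p$ per factor.

For $f\not\equiv0$ in some $H^p$, put
\[
u_r(\zeta)=\log|f(r\zeta)|\quad(\zeta\in\T^d),\qquad B(f)=\sup_{1/2\le r<1}\|u_r\|_1 .
\]
The integral $\int u_r\,dm$ is a finite, nondecreasing, convex function of $\log r$, and $\int u_r^+dm\le\|f\|_p^p/p$. Hence $B(f)<\infty$. Write $\cP_\tau h(\zeta)=P[h](\tau\zeta)$ for $0<\tau<1$. This operator is symmetric, and
\begin{equation}\label{eq:sub}
u_s\le\cP_{s/t}u_t,\qquad 0<s<t<1 .
\end{equation}
Near a zero this inequality improves by a definite amount.

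\begin{lem}\label{lem:zero}
Let $F\not\equiv0$ be holomorphic near $\overline{\D^d}$, and let $a,z\in\D^d$ satisfy $F(a)=0$ and $\rho(z,a)\le\eta<1$. Then
\[
\log|F(z)|\le P[\log|F|](z)-\Big(\frac{1-\eta}2\Big)^{2d}\log2 .
\]
\end{lem}

\begin{proof}
Composing with an automorphism, we may assume that $z=0$. The function $v=\log|F|-P[\log|F|]$ is nonpositive and separately subharmonic. Let $D_1\supseteq D_2$ be the polydiscs with center $a$ and radii $1-\eta$ and $(1-\eta)/2$; both lie in $\D^d$. By Jensen's formula on the complex lines through $a$, the volume mean of $\log|F|$ over $D_2$ is at most its mean over $D_1$ minus $\log2$. The two means of $P[\log|F|]$ are equal. Hence the mean of $v$ over $D_2$ is at most $-\log2$. Since $v\le0$ and $v(0)$ is at most the mean of $v$ over $\D^d$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:means}
\begin{itemize}
\item[(a)] If $h\ge0$ is bounded and $h(e^{i\theta}\zeta)=h(\zeta)$ for all $\theta$, then $\int u_rh\,dm$ is nondecreasing in $r$.
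\item[(b)] Let $1/2<s<1$ and $\varepsilon>0$, and let $g_N\to0$ weak$^*$ in $L^\infty(\T^d)$. There is $N_0$, independent of $f$, such that $|\int u_sg_N\,dm|\le\varepsilon B(f)$ for $N\ge N_0$.
\end{itemize}
\end{lem}

\begin{proof}
For (a), average over $\theta$ and use the subharmonicity of $x\mapsto\log|f(x\zeta)|$. For (b), let $s<t<\sqrt s$. By \eqref{eq:sub} and convexity,
\[
\|\cP_{s/t}u_t-u_s\|_1=\int(u_t-u_s)\,dm\le4B(f)\frac{\log(t/s)}{\log(1/s)} .
\]
Consequently
\[
\Big|\int u_sg_N\,dm\Big|\le B(f)\Big(4\frac{\log(t/s)}{\log(1/s)}\|g_N\|_\infty+\|\cP_{s/t}g_N\|_\infty\Big).
\]
The first term in parentheses is uniformly small if $t$ is close to $s$. For fixed $t$ the second tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
\emph{The construction.} Let $\phi(e^{i\theta})=\pi\max(\cos\theta,0)$ and
\[
\phi_N(\zeta)=\phi\big((\zeta^1\overline{\zeta^2})^N\big),\qquad\zeta\in\T^d .
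\]
As $N\to\infty$ we have $\phi_N\to1$ and $\one_{\{\phi_N>0\}}\to1/2$ weak$^*$, as one sees from the Fourier coefficients. A dyadic cube of order $\nu\ge1$ is a product of $d$ open dyadic arcs of measure $2^{-\nu}$. For such a cube $Q$, let $z_Q$ be the point with $R_{z_Q}=Q$. All its coordinates have modulus $r(\nu):=1-2^{-\nu}$.

We construct continuous functions $h_j\ge0$, integers $a_j<b_j$ and finite families of dyadic cubes $\cQ_j$, and we write $U_j=\{h_j>0\}$. Start with $h_0=1$ and $b_0=2$. At step $j\ge1$ put $h_j=h_{j-1}\phi_{N}$, with $N$ so large that $1/2<\int h_j\,dm<2$ and
\begin{align}
|Q\cap U_j|&\le\tfrac23|Q\cap U_{j-1}| &&\text{for all }Q\in\cQ_1\cup\dots\cup\cQ_{j-1},\label{eq:shrink}\\
\Big|\int u_{r(b_{j-1})}(h_j-h_{j-1})\,dm\Big|&\le2^{-j}B(f) &&\text{for all }f.\label{eq:switch}
\end{align}
The last requirement can be met by Lemma \ref{lem:means}(b).

For $\nu>j$ define the layer $\cL_{j,\nu}$ as follows. In each dyadic cube of order $\nu-j$ contained in $U_j$ select one subcube of order $\nu$, always in the same corner. Let $V_{j,\nu}$ be the union of the selected cubes. The function $h_j$ is uniformly continuous and has a zero in every cube not contained in $U_j$. Therefore $\int_{V_{j,\nu}}h_j\,dm\to2^{-jd}\int h_j\,dm$ as $\nu\to\infty$. Choose $a_j\ge b_{j-1}+j$ so large that for all $\nu\ge a_j$
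\begin{equation}\label{eq:layer}
\int_{V_{j,\nu}}h_j\,dm\ge2^{-jd-1},\qquad\big\|\cP_{r(\nu)/r(\nu+j)}h_j-h_j\big\|_\infty\le\frac{2^{-j}}{L2^{jd}} .
\end{equation}
Put $b_j=a_j+jL2^{jd}$, and let $\cQ_j$ be the union of the $L2^{jd}$ layers $\cL_{j,\nu}$ with $\nu=a_j,a_j+j,\dots,b_j-j$. Finally let $\Lambda=\{z_Q:Q\in\bigcup_j\cQ_j\}$.

\emph{Separation.} Let $Q\in\cQ_j$ have order $\nu$. Any other cube of the construction either has order differing from $\nu$ by at least $j$, or lies in the same layer and has its center at distance at least $2^{j-\nu}$ in some coordinate. By \eqref{eq:k}, $1-\rho(z_Q,z_{Q'})^2\le C2^{-j}$ for all $Q'\ne Q$. As each $\cQ_j$ is finite, both separation properties follow.

\emph{The Chang--Stein condition.} Fix $Q\in\cQ_j$. If $\cL_{i,\nu}$ is a later layer of the construction, then $i\ge j$ and $\nu-i$ is at least the order of $Q$. So the cubes of this layer which lie in $Q$ were selected from disjoint cubes contained in $Q\cap U_i$. By \eqref{eq:shrink} their total measure is at most $2^{-id}(2/3)^{i-j}|Q|$. Hence the cubes of the construction contained in $Q$ have total measure at most
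\[
|Q|+\sum_{i\ge j}L(2/3)^{i-j}|Q|\le4L|Q| .
\]
The maximal cubes of the construction inside an open set are disjoint, so $K(\Lambda)\le4L$.

\emph{Uniqueness.} Suppose that $f\in H^p$, $f\not\equiv0$, vanishes at points $z_Q'$ with $\rho(z_Q,z_Q')\le\eta$. Write $B=B(f)$ and
\[
J_j=\int u_{r(b_j)}h_j\,dm .
\]
Consider one of the layers $\cL_{j,\nu}$ of $\cQ_j$, and let $s=r(\nu)$, $t=r(\nu+j)$ and $\zeta\in Q\in\cL_{j,\nu}$. By \eqref{eq:k}, $\rho(s\zeta,z_Q)$ is bounded by an absolute constant less than $1$. Every coordinate $x$ of $s\zeta$ or of $z_Q'$ satisfies $1-|x|\ge c_\eta2^{-\nu}$, while $1-t=2^{-\nu-j}$. So for $j\ge j_0(\eta)$ we have $|x|<t$ and
\[
\rho(x,x/t)\le\frac{1-t}{t-|x|}\le\frac12 .
\]
By the triangle inequality for the hyperbolic metric, $\rho(s\zeta/t,z_Q'/t)\le\eta'$, where $\eta'<1$ depends only on $\eta$. Lemma \ref{lem:zero} applied to $F(z)=f(tz)$, together with \eqref{eq:sub}, gives
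\[
u_s\le\cP_{s/t}u_t-c\one_{V_{j,\nu}},\qquad c=c(d,\eta)>0 .
\]
Multiply by $h_j$, integrate, and use the symmetry of $\cP_{s/t}$ and \eqref{eq:layer}. We obtain
\[
\int u_{r(\nu+j)}h_j\,dm\ge\int u_{r(\nu)}h_j\,dm+c\,2^{-jd-1}-\frac{2^{-j}B}{L2^{jd}} .
\]
Now add these inequalities over the layers of $\cQ_j$, and then use Lemma \ref{lem:means}(a) and \eqref{eq:switch}. For $j\ge j_0$ this yields
\[
J_j\ge\int u_{r(a_j)}h_j\,dm+\frac{cL}2-2^{-j}B\ge J_{j-1}+\frac{cL}2-2^{1-j}B .
\]
Thus $\liminf_jJ_j/j\ge cL/2$.

On the other hand, $xy\le x\log x+e^y$ for $x\ge0$ and real $y$. Since $h_j\le\pi^j$ and $\int h_j\,dm<2$,
\[
pJ_j\le\int h_j\log h_j\,dm+\|f\|_p^p\le2j\log\pi+\|f\|_p^p .
\]
Comparing the two estimates we find $p\le4\log\pi/(cL)$.
\end{proof}

We end with the example announced in the introduction. Let $\sigma(z^1,z^2)=(z^1,\overline{z^2})$. This map preserves the moduli of the coordinates and the pseudo-hyperbolic distances in each coordinate. Sequences on the diagonal are a classical source of counterexamples, see \cite{Amar80,BCL}.

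\begin{prop}\label{prop:reflection}
For every $0<p<\infty$ there is a sequence $\Lambda\subseteq\D^2$ which is universally interpolating for $H^q$ for all $0<q<\infty$, while $\sigma(\Lambda)$ is not simply interpolating for $H^p$.
\end{prop}

\begin{proof}
Fix an integer $L>4/p$. Let $(x_n)$ consist of $L2^\nu$ equally spaced points on each of the circles $|x|=r(\nu)$, $\nu\ge1$. Then $\gamma=\inf_{n\ne l}\rho(x_n,x_l)>0$. Put $\lambda_n=(x_n,\overline{x_n})$.

Suppose that $f\in H^p$ vanishes at all points of $\sigma(\Lambda)$ except exactly one. By Jensen's formula, the mean of $\log|f(x,x)|$ over $|x|=r(\nu)$ is at least $L\nu/2-O(1)$. By the pointwise bound for $H^p$ it is at most $2\nu/p+O(1)$. This is impossible, so $\sigma(\Lambda)$ is not simply interpolating.

The rectangles of $\sigma(\Lambda)$ are the squares $I_{x_n}\times I_{x_n}$. For any arc $I$, the sum of $|I_{x_n}|^2$ over the arcs $I_{x_n}\subseteq3I$ with $|I_{x_n}|\le|I|$ is at most $6L|I|^2$. Vitali's covering lemma then gives $K(\Lambda)=K(\sigma(\Lambda))\le6L$. The functions
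\[
F_n(z)=1-\frac{z^1-x_n}{1-\overline{x_n}z^1}\cdot\frac{z^2-\overline{x_n}}{1-x_nz^2}
\]
are bounded by $2$ and satisfy $F_n(\lambda_l)=1-\rho(x_n,x_l)^2$. Let $1<q<\infty$, and replace $\psi_n^2$ by $F_n^N\psi_n^2$ in the proof of Proposition \ref{prop:small}. By \eqref{eq:absolute}, the new operator $E$ still maps $\ell^q(w)$ into $H^q$, and the new matrix $A$ has norm at most $CL(1-\gamma^2)^N$ on $\ell^q(w)$. For large $N$ this is less than $1$, so $\Lambda$ is universally interpolating for $H^q$. Lemma \ref{lem:amar} covers $q\le1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Amar80} E. Amar, \emph{Interpolation dans le polydisque de $\mathbb{C}^n$}, Illinois J. Math. \textbf{24} (1980), no.~3.

\bibitem{Amar08} E. Amar, \emph{On linear extension for interpolating sequences}, Studia Math. \textbf{186} (2008), 251--265.

\bibitem{Amar20} E. Amar, \emph{Carleson measures and $H^p$ interpolating sequences in the polydisc}, arXiv:1911.07038.

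\bibitem{BCL} B. Berndtsson, S.-Y. A. Chang and K.-C. Lin, \emph{Interpolating sequences in the polydisc}, Trans. Amer. Math. Soc. \textbf{302} (1987), 161--169.

\bibitem{Carleson58} L. Carleson, \emph{An interpolation problem for bounded analytic functions}, Amer. J. Math. \textbf{80} (1958), 921--930.

\bibitem{CCLV} P. G. Casazza, O. Christensen, A. M. Lindner and R. Vershynin, \emph{Frames and the Feichtinger conjecture}, Proc. Amer. Math. Soc. \textbf{133} (2005), 1025--1033.

\bibitem{CD} N. Chalmoukis and A. Dayan, \emph{Simply interpolating and Carleson sequences for Hardy spaces in the polydisc}, J. Geom. Anal. \textbf{35} (2025), Paper No.~319; arXiv:2412.09099.

\bibitem{Chang} S.-Y. A. Chang, \emph{Carleson measure on the bi-disc}, Ann. of Math. (2) \textbf{109} (1979), 613--620.

\bibitem{DS} P. Duren and A. P. Schuster, \emph{Finite unions of interpolation sequences}, Proc. Amer. Math. Soc. \textbf{130} (2002), 2609--2615.

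\bibitem{Hormander} L. H\"ormander, \emph{$L^p$ estimates for (pluri-)subharmonic functions}, Math. Scand. \textbf{20} (1967), 65--78.

\bibitem{Kabaila} V. Kabaila, \emph{Interpolation sequences for the $H_p$ classes in the case $p<1$}, Litovsk. Mat. Sb. \textbf{3} (1963), 141--147.

\bibitem{LPR} A. Limani, K.-M. Perfekt and E. Rydhe, \emph{Carleson embeddings, weak factorisation and Hankel forms in the bidisc}, preprint (2026), arXiv:2612.24626.

\bibitem{Lovasz} L. Lov\'asz, \emph{On decomposition of graphs}, Studia Sci. Math. Hungar. \textbf{1} (1966), 237--238.

\bibitem{MSS} A. W. Marcus, D. A. Spielman and N. Srivastava, \emph{Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem}, Ann. of Math. (2) \textbf{182} (2015), 327--350.

\bibitem{Rochberg} R. Rochberg, \emph{Interpolation by functions in Bergman spaces}, Michigan Math. J. \textbf{29} (1982), 229--236.

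\bibitem{Rudin} W. Rudin, \emph{Function Theory in Polydiscs}, W. A. Benjamin, New York, 1969.

\bibitem{SS61} H. S. Shapiro and A. L. Shields, \emph{On some interpolation problems for analytic functions}, Amer. J. Math. \textbf{83} (1961), 513--532.

\bibitem{Thomas} P. J. Thomas, \emph{Hardy space interpolation in the unit ball}, Indag. Math. \textbf{49} (1987), 325--351.

\bibitem{Var71} N. Th. Varopoulos, \emph{Sur la r\'eunion de deux ensembles d'interpolation d'une alg\`ebre uniforme}, C. R. Acad. Sci. Paris S\'er. A \textbf{272} (1971), 950--952.

\bibitem{Var72} N. Th. Varopoulos, \emph{Sur un probl\`eme d'interpolation}, C. R. Acad. Sci. Paris S\'er. A \textbf{274} (1972), 1539--1542.

\end{thebibliography}

\end{document}
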